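\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cov}{\operatorname{cov}}
\newcommand{\htop}{h_{\rm top}}

\begin{document}

\title[The entropy conjecture for subanalytic maps]{Shub's entropy conjecture for semialgebraic and subanalytic maps of class $\mathcal C^1$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 37B40. Secondary 14P10, 32B20, 03C64}
\keywords{Entropy conjecture, tail entropy, volume growth, subanalytic map, $\Lambda_p$-regular function}

\begin{abstract}
We show that the topological entropy of a subanalytic (for instance, semialgebraic) $\mathcal C^1$ self-map of a compact analytic manifold is at least the logarithm of its spectral radius in homology, and that such a map is asymptotically entropy expansive. Both statements fail for general $\mathcal C^1$-maps and for semialgebraic Lipschitz maps. The proof covers all finite compositions of $\mathcal C^\infty$-maps and of $\mathcal C^{1,\alpha}$-maps definable in an o-minimal structure. We apply it to measures of maximal entropy and to continuity of entropy in families.
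\end{abstract}
\maketitle

\section{Introduction}

The entropy conjecture of Shub \cite{Sh} states that a $\mathcal C^1$-map $f:M\longrightarrow M$ of a compact manifold without boundary satisfies
\begin{equation}\label{EC}
\htop(f)\geq \log \operatorname{sp}(f_*),
\end{equation}
where $\operatorname{sp}(f_*)$ is the spectral radius of the map induced on $H_*(M,\Real)$. The inequality is known for homology of degree one \cite{Ma} and of top degree \cite{MP}, and for diffeomorphisms away from tangencies \cite{LVY}. Yomdin \cite{Y2} proved it for all $\mathcal C^\infty$-maps. By the same method, Buzzi \cite{Bu} showed that these maps are \emph{asymptotically entropy expansive}; i.e. their tail entropy $h^*(f)$ is zero (cf. also \cite{N2}). To define the latter, put
$$
d_n(x,y):=\max_{0\leq j\leq n}\dist(f^jx,f^jy),
$$
and let $\cov_n(X,\rho)$ be the least number of sets of $d_n$-diameter at most $\rho$ which cover $X$. Then
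$$
h^*(f):=\lim_{\varepsilon\to0}\,\lim_{\rho\to0}\,\limsup_{n\to\infty}\frac1n\log\sup_X\cov_n(X,\rho),
$$
where $X$ runs over the sets of $d_n$-diameter at most $\varepsilon$.

\medskip
For maps of class $\mathcal C^r$, the estimates of Yomdin and Buzzi carry an error term $r^{-1}\dim M\log^+\|Df\|_\infty$. Tail entropy can indeed be positive for every finite $r$ (cf. \cite{M1}), and \eqref{EC} has recently been disproved for $\mathcal C^1$-maps \cite{OA}. Semialgebraic maps, such as splines, usually have only finite smoothness. For them, as far as we know, both questions have remained open beyond the cases listed above and the piecewise monotone maps of dimension one \cite{MS}. We answer both, in every dimension.

\begin{thm}\label{main}
Let $M$ be a compact real analytic manifold and let $f:M\longrightarrow M$ be a subanalytic map of class $\mathcal C^1$; for example, a semialgebraic $\mathcal C^1$-map of a Nash manifold. Then $\htop(f)\geq\log\operatorname{sp}(f_*)$ and $h^*(f)=0$.
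\end{thm}

The idea behind the proof comes from the semialgebraic Calder\'on-Zygmund theorem of Kocel-Cynk, Paw{\l}ucki and Valette \cite{KPV}. Away from a thin set, a definable Lipschitz function is $\Lambda_p$-regular: its derivatives up to any given order $p$ obey the Calder\'on-Zygmund estimates. In \cite{KPV} this allows a Whitney-type construction to be carried out with finitely many definable pieces. Here it substitutes for the higher derivatives which $f$ does not have. The argument applies to a wider class of maps. We fix an o-minimal structure on the real field (cf. \cite{DM}), to which the word \emph{definable} will refer.

\begin{defn}
A map between $\mathcal C^\infty$-manifolds is \emph{tame} if near every point it is, in charts, a finite composition of maps between open subsets of Euclidean spaces, each of which is either of class $\mathcal C^\infty$, or definable and of class $\mathcal C^{1,\alpha}$ for some $\alpha>0$.
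\end{defn}

\begin{thm}\label{tame}
Let $f$ be a tame self-map of a compact $\mathcal C^\infty$-manifold $M$. Then $h^*(f)=0$, and every $\mathcal C^\infty$-map $\sigma:[0,1]^k\longrightarrow M$, where $1\leq k\leq\dim M$, satisfies
\begin{equation}\label{vol}
\limsup_{n\to\infty}\frac1n\log\int_{[0,1]^k}\|{\wedge^k}D(f^n\circ\sigma)\|\leq\htop(f).
\end{equation}
In particular, \eqref{EC} holds.
\end{thm}

Theorem \ref{tame} contains the theorems of Yomdin and Buzzi on $\mathcal C^\infty$-maps. It also contains Theorem \ref{main}. Indeed, in a polynomially bounded structure, such as that of globally subanalytic sets, a continuous definable map on a compact set is H\"older (cf. \cite{DM}). Applying this to the derivative, we see that in such a structure all definable $\mathcal C^1$-maps are tame.

Most of the paper is concerned with the following covering estimate. In it $d_n$ refers to the map $F$, and $\Real^k$ stands for $\Real^k\times\{0\}\subset\Real^d$.

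\begin{thm}\label{cover}
Let $F$ be a tame map from a neighborhood of a compact set $K\subset\Real^d$ to $\Real^d$, with $F(K)\subset K$. For every $\gamma>0$ there is $\varepsilon>0$ such that
$$
\cov_n(X,\rho)\leq e^{\gamma n}\rho^{-k-\gamma},
$$
whenever $n\geq1$, $0\leq k\leq d$, $0<\rho\leq\varepsilon$ and $X\subset K\cap\Real^k$ has $d_n$-diameter at most $\varepsilon$.
\end{thm}

Yomdin's proof reparametrizes the orbits step by step and makes the constant lost at each step negligible by passing to a high iterate. For a definable map this constant would depend on the complexity of the iterate, so we proceed differently. We regard an orbit segment as a solution of the system $x_{j+1}=F(x_j)$ and refine its description from precision $\delta$ to precision $\delta^2$. The linearized system has few small singular values. Using $\Lambda_p$-regularity, we show that the cost of a refinement is essentially determined by those below $\delta^r$, where $r$ is as large as we please.

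Several ingredients are adapted from elsewhere. The bound on small singular values is the determinant argument of Craig and Simon \cite{CS} for the density of states, and the large ones are eliminated by Lyapunov-Schmidt reduction. Proposition \ref{inverse} is in the spirit of Yomdin's quantitative Sard theorem \cite{Y1}. The change of variable in Section 3 is the one used for $\mathcal C^p$-parametrizations in \cite{Gr} and \cite{PW}.

\section{$\Lambda_p$-regular functions and cells}

A \emph{definable family} of sets or maps is a family whose total graph is definable. We freely use the monotonicity, cell decomposition and uniform finiteness theorems \cite{DM}.

Following \cite{KPa} and \cite{KPV}, we call a $\mathcal C^p$-function $g$ on an open set $\varOmega$ \emph{$\Lambda_p$-regular} with constant $C$ if
$$
|D^\beta g(x)|\leq C\dist(x,\partial\varOmega)^{1-|\beta|}\qquad(x\in\varOmega,\ 1\leq|\beta|\leq p).
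$$
The next lemma is the one-variable case of the basic estimate of that theory (cf. \cite{Gr}, \cite{KPa} and \cite[Proposition 2.4]{KPV}).

\begin{lem}\label{onevar}
Let $\chi$ be a $\mathcal C^{p+1}$-function on a bounded open interval $\varDelta$. Suppose that $|\chi'|\leq1$ and that none of $\chi'',\dots,\chi^{(p+1)}$ changes sign. Then $\chi$ is $\Lambda_p$-regular with a constant depending only on $p$.
\end{lem}

\begin{proof}
Let $2\leq i\leq p$, $u\in\varDelta$ and $a:=\frac12\dist(u,\partial\varDelta)$. The function $|\chi^{(i)}|$ is monotone, so it is at least $|\chi^{(i)}(u)|$ on an interval of length $a$ with endpoint $u$. Integrating over this interval and using the estimate for $i-1$, we get $a|\chi^{(i)}(u)|\leq Ca^{2-i}$.
\end{proof}

A \emph{$\Lambda_p$-regular cell} is an open cell whose finite bounding functions are $\Lambda_p$-regular at every level, or the graph of a $\Lambda_p$-regular map over such a cell (cf. \cite[Definition 2.1]{KPV}). We need the decomposition into such cells for $p=1$, with parameters.

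\begin{thm}[\cite{Ku}, {\cite[Section 1]{KP}}]\label{cells}
For every definable family of subsets of $\Real^l$ there is a constant $C$ such that each member is a union of at most $C$ sets $S$ with the following properties. After an orthogonal change of coordinates, $S$ is a $\Lambda_1$-regular cell, and any $w,w'\in S$ are joined in $S$ by a path of length at most $C|w-w'|$.
\end{thm}

For a linear map $T$ between Euclidean spaces and $s>0$, let $\nu(T,s)$ be the greatest dimension of a subspace on which $|Tv|\leq s|v|$. It equals the number of eigenvalues of $T^*T$ not exceeding $s^2$. Directly from the definition,
\begin{gather}
\nu(T,s)\leq\nu(T',s+\|T-T'\|),\label{nu1}\\
\nu(T,s)-\operatorname{codim}E\leq\nu(T|E,s)\leq\nu(T,s),\label{nu2}
\end{gather}
and, for mutually orthogonal subspaces $E_i$ with mutually orthogonal images,
\begin{equation}\label{nu3}
\textstyle\sum_i\nu(T|E_i,s)\leq\nu(T,s).
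\end{equation}

\begin{lem}\label{rows}
Let $T:E\longrightarrow\Real^N$ be linear and $l:=\dim E$. There is a set $H$ of at most $l$ coordinates such that the map $T_H$ formed by these components of $T$ satisfies $|Tv|\leq\sqrt{Nl}\,|T_Hv|$ for all $v\in E$.
\end{lem}

\begin{proof}
Among the components of $T$ choose a basis of their span with the greatest volume. By Cramer's rule, every component is a combination of the chosen ones with coefficients in $[-1,1]$.
\end{proof}

\begin{prop}\label{inverse}
For every definable family of $\mathcal C^1$-maps $\varPsi:\varOmega_\varPsi\longrightarrow\Real^{l'}$, with $\varOmega_\varPsi$ open in $\Real^l$, there is a constant $C$ with the following property. For each $\varPsi$ and each integer $q\geq0$, the set $\{u:\nu(D\varPsi(u),1)\leq q\}$ is covered by at most $C$ sets, on each of which
$$
|u-u'|\leq C\big(|\pi(u)-\pi(u')|+|\varPsi(u)-\varPsi(u')|\big)
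$$
for some projection $\pi$ onto at most $q$ coordinates.
\end{prop}

\begin{proof}
Let $\nu(D\varPsi(u),1)\leq q$, and let $E$ be spanned by the eigenvectors of $D\varPsi(u)^*D\varPsi(u)$ with eigenvalues at most $1$. Lemma \ref{rows}, applied to the inclusion $E\subset\Real^l$, gives a projection $\pi$ onto at most $q$ coordinates with $|v|\leq l|\pi v|$ on $E$. The component of any $v\in\Real^l$ orthogonal to $E$ has norm at most $|D\varPsi(u)v|$. Hence
$$
|v|\leq(l+1)\big(|\pi v|+|D\varPsi(u)v|\big)\qquad(v\in\Real^l).
$$
Put $\varPhi:=(\pi,\varPsi)$ and $c:=1/(2l+2)$. Then $u$ belongs to the open definable set $\varOmega_\pi$ on which $|D\varPhi\,v|>c|v|$ for all $v\neq0$. There are at most $2^l$ projections, so it suffices to treat one $\varOmega_\pi$.

Every point of $\varOmega_\pi$ has a neighborhood on which
\begin{equation}\label{local}
|\varPhi(u)-\varPhi(u')|\geq c|u-u'|.
\end{equation}
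The fibers of $\varPhi|\varOmega_\pi$ are therefore discrete, hence finite and of bounded cardinality. Ordering them lexicographically, we cover $\varOmega_\pi$ by the images of boundedly many definable sections $g$ of $\varPhi$. By cell decomposition with parameters we may assume that each $g$ is continuous. By Theorem \ref{cells} we may further assume that its domain is one of the sets $S$ described there. By \eqref{local}, $g$ multiplies the length of a path in $S$ by at most $1/c$. Thus $g$ is Lipschitz with a uniform constant, which is the required inequality on $g(S)$.
\end{proof}

\section{Approximation by linear subspaces}

The image of a polynomial map $\Real^l\longrightarrow\Real^N$ spans a subspace whose dimension is bounded in terms of $l$ and the degree, however large $N$ is. This section provides a substitute for definable maps.

\begin{prop}\label{subspaces}
Let $\mathcal P$ be a definable family of functions $[0,1]^l\longrightarrow[-1,1]$ and let $\eta>0$. There is a constant $C$ such that, for any $N\geq1$, any $\psi_1,\dots,\psi_N\in\mathcal P$ and any $\sigma\in(0,\frac12)$, one can find at most $CN^C\sigma^{-\eta}$ linear subspaces of $\Real^N$, of dimension at most $C$, such that every value of $\psi:=(\psi_1,\dots,\psi_N)$ is within $C\sigma$ of one of them in the maximum norm.
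\end{prop}

\begin{proof}
We use induction on $l$. For $l=0$ a single line suffices. Let $l\geq1$ and write the points of the cube as $(z,u)$, where $u\in[0,1]$. Primes denote derivatives in $u$. Adding one function to the family and to the list, we may assume that $\psi_1(z,u)=u$. Fix an integer $p\geq2$ with $2/p\leq\eta/2$.

\medskip
\emph{Step 1: $\Lambda_p$-regularity along the fibers.} For $\varphi,\tilde\varphi\in\mathcal P$ and fixed $z$, call a point of $(0,1)$ \emph{good} if, on some neighborhood of it,
\begin{itemize}
\item $\varphi(z,\cdot)$ and $\tilde\varphi(z,\cdot)$ are of class $\mathcal C^{p+1}$;
\item $\varphi'$ and $|\varphi'|-|\tilde\varphi'|$ have constant signs in $\{-,0,+\}$;
\item if $\varphi'\neq0$, the functions $(\frac1{\varphi'}\frac{d}{du})^i\tilde\varphi$, $1\leq i\leq p+1$, have constant signs.
\end{itemize}
The remaining points of $[0,1]$ form a finite set $\varXi(\varphi,\tilde\varphi,z)$. It depends definably on the data, so its cardinality is at most some $c_0$. Let $\varXi(z)$ be the union of the sets $\varXi(\psi_i,\psi_j,z)$ over all $i,j$.

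Let $\varDelta$ be a component of $[0,1]\setminus\varXi(z)$. There is an index $i$ such that $|\psi_j'|\leq|\psi_i'|$ on $\varDelta$ for all $j$; in particular, $|\psi_i'|\geq1$. So $\psi_i(z,\cdot)$ maps $\varDelta$ diffeomorphically onto an interval of length at most $2$. Let $\theta:(0,1)\longrightarrow\varDelta$ be the bijection for which $s\longmapsto\psi_i(z,\theta(s))$ is affine and increasing. By Lemma \ref{onevar} and an affine change of variable, the functions $\chi_j(s):=\psi_j(z,\theta(s))$ satisfy
\begin{equation}\label{CZ}
|\chi_j'(s)|\leq2,\qquad|\chi_j^{(p)}(s)|\leq C\min(s,1-s)^{1-p}.
\end{equation}

\medskip
\emph{Step 2: Whitney intervals.} Cover $(0,1)$ by $(0,\sigma]$, $[1-\sigma,1)$ and by intervals $I$ of length at most $\sigma^{1/p}\dist(I,\{0,1\})$. Subdividing dyadic intervals, we can do this with at most $C\sigma^{-1/p}\log(1/\sigma)\leq C\sigma^{-2/p}$ intervals. In each interval $I$ of the covering take the points $s_1,\dots,s_p$ which divide it into $p+1$ equal parts. Let $\lambda_1,\dots,\lambda_p$ be the Lagrange polynomials for these nodes. They have sum $1$ and are bounded on $I$ in terms of $p$. Then
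$$
\Big|\chi_j(s)-\sum_{a=1}^p\lambda_a(s)\chi_j(s_a)\Big|\leq C\sigma\qquad(s\in I).
$$
For the two end intervals this follows from the first estimate in \eqref{CZ}. For the others it follows from the second one and the interpolation remainder formula. Hence, for every $u\in\varDelta$ there is an interval $I$ such that
\begin{equation}\label{interp}
\Big|\psi(z,u)-\sum_{a=1}^p\lambda_a\,\psi(z,u_a)\Big|_\infty\leq C\sigma,
\end{equation}
where $u_a:=\theta(s_a)$ and the $\lambda_a$ are numbers with $|\lambda_a|\leq C$.

\medskip
\emph{Step 3: counting the nodes.} Each endpoint of $\varDelta$ is specified by a pair of indices $(i',j')$ and by its position in $\varXi(\psi_{i'},\psi_{j'},z)$. Given $z$, the points $u_1,\dots,u_p$ are thus determined by a \emph{label} consisting of five indices, two integers not exceeding $c_0$, and the interval $I$.

Conversely, every label defines functions $u_a(z)$ on the whole of $[0,1]^{l-1}$. We use the above recipe if the two specified points exist, are in increasing order, and $\psi_i(z,\cdot)$ is continuous and strictly monotone on the open interval between them. Otherwise we put $u_a(z):=0$. To deal with $u\in\varXi(z)$, we add labels specifying a single point, for which all the $u_a(z)$ equal that point (or $0$, if it does not exist).

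There are at most $CN^5\sigma^{-\eta/2}$ labels, and for every $(z,u)$ the estimate \eqref{interp} holds with $u_a=u_a(z)$ for one of them. Regarding $s_a$ as a real parameter, we see that all the functions $z\longmapsto\psi_j(z,u_a(z))$ belong to one definable family, which does not depend on $N$ or $\sigma$.

For each label, apply the induction hypothesis with $\eta/2$ to these $pN$ functions. To each resulting subspace of $(\Real^N)^p$ assign the sum of its $p$ projections to $\Real^N$. By \eqref{interp}, these sums have the required properties.
\end{proof}

\section{Proof of Theorem \ref{cover}}

We prove the theorem uniformly over families of the following kind. Let $B_c$ be the open ball of radius $c$ centered at $0$.

\begin{defn}\label{unif}
A family $\mathcal F$ of maps from neighborhoods of a compact set $K\subset\Real^d$ to $\Real^{d'}$ is \emph{uniformly tame on $K$} if there is $\alpha\in(0,1]$ with the following property. For every $R\geq1$ there are $c,C>0$ and a definable family $\mathcal G$ of $\mathcal C^1$-maps $G:B_c\longrightarrow\Real^{d'}$ with
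$$
G(0)=0,\qquad\|DG\|\leq C,\qquad\|DG(u)-DG(u')\|\leq C|u-u'|^\alpha,
$$
such that, for all $F\in\mathcal F$ and $y\in K$, the map $F$ is of class $\mathcal C^1$ on $y+B_c$ and some $G\in\mathcal G$ satisfies
$$
\|DF(y+u)-DG(u)\|\leq C|u|^R\qquad(u\in B_c).
$$
We call $G$ a \emph{model of order $R$} for $F$ at $y$.
\end{defn}

Note that then $DG(0)=DF(y)$ and $|F(y+u)-F(y)-G(u)|\leq C|u|^{R+1}$.

\begin{lem}\label{models}
A tame map is uniformly tame on every compact subset of its domain. A definable family of maps with bounded $\mathcal C^{1,\alpha}$-norms on a fixed neighborhood of $K$ is uniformly tame on $K$.
\end{lem}

\begin{proof}
For definable maps and families take $G(u):=F(y+u)-F(y)$. For a $\mathcal C^\infty$-map take a Taylor polynomial of this function. The property passes to finite unions of compact sets, so it remains to consider a composition $F_2\circ F_1$. We may assume that both factors have the same exponent $\alpha$. Let $G_1$, $G_2$ be models of order $R/\alpha$ at $y$ and $F_1(y)$. On a smaller ball,
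$$
\|DF_2(F_1(y+u))-DG_2(G_1(u))\|\leq C|u|^{R/\alpha}+C\big(|u|^{R/\alpha}\big)^\alpha\leq C'|u|^R.
$$
By the chain rule, $G_2\circ G_1$ is a model of order $R$, again with exponent $\alpha$.
\end{proof}

From now on $\mathcal F$ is uniformly tame on $K$, with $d'=d$ and $F(K)\subset K$ for all $F\in\mathcal F$. No constant will depend on the choice of $F\in\mathcal F$, on $n$ or on $k$. Using models of order $1$, fix $L$ such that $\|DF(x)\|\leq L$ and $\|DF(x)-DF(y)\|\leq L|x-y|^\alpha$ for all nearby $x,y\in K$.

For $x\in K$ write $x_j:=F^j(x)$. Let $V:=\Real^k\times(\Real^d)^n$, with elements $v=(v_0,\dots,v_n)$ and with the Euclidean norm. Define $J(x):V\longrightarrow(\Real^d)^n$ by
$$
(J(x)v)_j:=v_{j+1}-DF(x_j)v_j\qquad(0\leq j<n).
$$
Put $\varTheta:=d\log(1+L)$.

\begin{lem}\label{few}
Let $t_i=2^it_0$ for $0\leq i\leq i_*$, where $t_0>0$, and let $\tau:=t_{i_*}$. For every $x\in K$ and $\beta>0$,
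$$
\sum_{i<i_*}t_i\,\nu\big(J(x),e^{-\beta t_i}\big)\leq k\tau+\frac{2\varTheta n}{\beta}.
$$
\end{lem}

\begin{proof}
The restriction $U$ of $J=J(x)$ to $\{v_0=0\}$ is triangular with ones on the diagonal. Since $JJ^*\geq UU^*$, we have $\det JJ^*\geq1$. Let $s_1,\dots,s_{dn}$ be the square roots of the eigenvalues of $JJ^*$. They are at most $1+L$ and their product is at least $1$, so
$$
\sum_a\log^+(1/s_a)\leq\sum_a\log^+s_a\leq\varTheta n.
$$
Now $\nu(J,s)=k+\#\{a:s_a\leq s\}$. The term $k$ contributes at most $k\tau$. The value $s_a$ is counted only when $t_i\leq\beta^{-1}\log(1/s_a)$, and the sum of these $t_i$ is at most $2\beta^{-1}\log^+(1/s_a)$.
\end{proof}

Fix $r\geq1$, an integer $m\geq1$ and $\kappa\in(0,\frac12]$, to be chosen at the end, and put
$$
R:=(r+6)/\alpha.
$$
It is important that $R$ does not depend on $m$. In the next two lemmas $t:=\log(1/\delta)$. The constants $C$, and the meaning of ``$\delta$ sufficiently small'', may depend on $\mathcal F$, $K$, $r$, $m$ and $\kappa$. For an interval of integers $I\subset[0,n]$, let $V_I$ consist of those $v\in V$ with $v_j=0$ for $j\notin I$, and let $J_I(x):=J(x)|V_I$.

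\begin{lem}\label{block}
Let $\delta$ be sufficiently small and let $I=[i_-,i_+]$ have at most $\lceil t^2\rceil$ elements. Let $Y\subset K\cap\Real^k$ have $d_n$-diameter at most $\delta$, and suppose that $F^j(Y)$ has diameter at most $\delta^R$ for $j\in\{i_--1,i_++1\}\cap[0,n]$. Suppose also that, for an integer $q\leq m+d$ and all $x\in Y$,
$$
\nu\big(J_I(x),\delta^{2\alpha/3}\big)\leq m+d,\qquad\nu\big(J_I(x),\delta^r\big)\leq q.
$$
Then $Y$ is a union of at most $\delta^{-q-\kappa}$ sets, on each of which $|x_j-x_j'|\leq\delta^2$ for all $j\in I$.
\end{lem}

\begin{proof}
\emph{Step 1: the equations.} Fix $y\in Y$. To $x\in Y$ assign the vector $v=v(x)\in V_I$ with $v_j:=x_j-y_j$ for $j\in I$. Then $|v|\leq\varrho:=2t\delta$.

Let $G_j$ be a model of order $R$ for $F$ at $y_j$. For $u\in V_I$ with $|u|<2\varrho$ put
$$
P(u)_j:=u_{j+1}-G_j(u_j)\qquad\big(j\in[i_--1,i_+]\cap[0,n-1]\big).
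$$
The map $P$ has $N\leq Ct^2$ scalar components. The operators $J_I(x)$ vanish in all other rows, so we regard them as maps to $\Real^N$ too. We have $T:=DP(0)=J_I(y)$. The identities $x_{j+1}=F(x_j)$ and the assumption at the two ends of $I$ give
\begin{equation}\label{eqs}
|P(v(x))|\leq Ct\delta^R,\qquad\|DP(v(x))-J_I(x)\|\leq C\delta^R.
\end{equation}
Write $P=T-Q$, where $Q(u)_j=G_j(u_j)-DG_j(0)u_j$. The derivative of $Q$ is block diagonal, so
\begin{equation}\label{holder}
DQ(0)=0,\qquad\|DQ(u)-DQ(u')\|\leq C|u-u'|^\alpha.
\end{equation}

Let $E_0\subset V_I$ be spanned by the eigenvectors of $T^*T$ with eigenvalues at most $\delta^{4\alpha/3}$, and let $\pi_0$ be the orthogonal projection onto it. By assumption $\dim E_0\leq m+d$. Let $S$ be the orthogonal projection onto $T(E_0^\perp)$ followed by the inverse of $T|E_0^\perp$. Then $\|S\|\leq\delta^{-2\alpha/3}$ and $ST=\operatorname{id}-\pi_0$. Therefore
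\begin{equation}\label{LS}
v=\pi_0v+SQ(v)+SP(v).
\end{equation}

\medskip
\emph{Step 2: reduction to bounded dimension.} We claim that, for every integer $i\geq0$ and every $\eta>0$, the following holds for sufficiently small $\delta$. There are at most $\delta^{-\eta}$ subspaces of $V_I$, of dimension bounded by a constant (depending also on $i$ and $\eta$), such that every $v(x)$, $x\in Y$, is within distance
$$
\delta^{i\alpha/4}\varrho+\delta^{R-1}
$$
of one of them.

For $i=0$ take the zero subspace. Assume the claim for $i$ and $\eta/2$. Let $E$ be one of the subspaces it provides, let $v=v(x)$ be within the stated distance of $E$, and let $u$ be the orthogonal projection of $v$ onto $E$. Then $|u|\leq\varrho$, and by \eqref{holder}
\begin{equation}\label{contr}
|SQ(v)-SQ(u)|\leq C\delta^{-2\alpha/3}\varrho^\alpha|v-u|\leq\tfrac12\delta^{\alpha/4}|v-u|.
\end{equation}

Choose orthonormal coordinates on $E$. Each scalar component of $Q|E$ is obtained from a single model $G_j$ and linear maps between spaces of bounded dimension. Restrict the components to the ball of radius $\varrho$, rescale this ball into the unit cube and extend by zero. We obtain $N$ functions with values in $[-1,1]$, from a definable family which does not depend on $\delta$, $I$ or $E$.

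Apply Proposition \ref{subspaces} with $\sigma=\delta^R$ and the exponent $\eta/(4R)$. It gives at most $CN^C\delta^{-\eta/4}\leq\delta^{-\eta/2}$ subspaces $W\subset\Real^N$ of bounded dimension, depending on $E$ but not on $u$, such that $Q(u)$ is within $Ct\delta^R$ of one of them. For this $W$, by \eqref{eqs}, \eqref{LS} and \eqref{contr},
$$
\dist(v,E_0+SW)\leq\tfrac12\delta^{\alpha/4}|v-u|+Ct\delta^{R-2\alpha/3}\leq\delta^{(i+1)\alpha/4}\varrho+\delta^{R-1}.
$$
There are at most $\delta^{-\eta}$ subspaces $E_0+SW$ in all, and their dimensions are bounded. This proves the claim.

\medskip
\emph{Step 3: covering within a subspace.} Use the claim with $i=\lceil4R/\alpha\rceil$ and $\eta=\kappa/2$. Fix one of the subspaces $E$, of dimension $l\leq C$, and consider those $x\in Y$ for which $\dist(v(x),E)\leq2\delta^{R-1}$. Let $u=u(x)$ be the orthogonal projection of $v(x)$ onto $E$. By \eqref{eqs} and \eqref{holder},
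$$
|P(u)|\leq\delta^{R-2},\qquad\|DP(u)-J_I(x)\|\leq C\delta^{\alpha(R-1)}\leq\tfrac12\delta^r.
$$
By \eqref{nu1} and \eqref{nu2}, $\nu(DP(u)|E,\frac12\delta^r)\leq q$. Since $\sqrt{Nl}\,\delta\leq\frac12$, Lemma \ref{rows} gives a set $H$ of at most $l$ components such that
$$
\nu\big(DP_H(u)|E,\delta^{r+1}\big)\leq q.
$$
There are at most $(N+1)^l$ possibilities for $H$. We fix one and keep only the corresponding points $x$.

In orthonormal coordinates on $E$, the map $\varPsi:=\delta^{-r-1}P_H|E$ belongs to a fixed definable family, because it involves at most $l$ models. At the points $u(x)$ we have $\nu(D\varPsi,1)\leq q$ and $|\varPsi|\leq\delta^{R-r-3}\leq\delta^3$. Proposition \ref{inverse} splits these points into at most $C_1$ sets, on each of which
$$
|u-u'|\leq C_1\big(|\pi(u)-\pi(u')|+2\delta^3\big),
$$
where $C_1$ is a constant and $\pi$ is a projection onto at most $q$ coordinates. As $|\pi(u)|\leq\varrho$, we can split each set into at most $(Ct/\delta)^q$ parts on which $|\pi(u)-\pi(u')|\leq\delta^2/(2C_1)$. On such a part
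$$
|v(x)-v(x')|\leq\tfrac12\delta^2+2C_1\delta^3+4\delta^{R-1}\leq\delta^2.
$$
The total number of parts is at most $\delta^{-\kappa/2}(N+1)^CC_1(Ct/\delta)^q$. Since $N\leq Ct^2$ and $q\leq m+d$, this is at most $\delta^{-q-\kappa}$.
\end{proof}

\begin{lem}\label{stage}
Let $\delta$ be sufficiently small and let $X\subset K\cap\Real^k$ have $d_n$-diameter at most $\delta$. Suppose that $\nu(J(x),\delta^{\alpha/2})\leq A$ and $\nu(J(x),\delta^r)\leq B$ for all $x\in X$. Then
$$
\log\cov_n(X,\delta^2)\leq t\Big[B+(dR+1)\Big(\frac Am+\frac{n+1}{t^2}\Big)+2\kappa\Big].
$$
\end{lem}

\begin{proof}
Fix $y\in X$. We divide the integers of $[0,n]$ into \emph{blocks} and \emph{cuts} by a stopping rule. A block $I$, starting at $0$, is extended one element at a time until $\nu(J_I(y),\delta^{\alpha/2})\geq m$, or $I$ has $\lceil t^2\rceil$ elements, or $I$ reaches $n$. The next integer, if there is one, is a cut. The next block starts after it.

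By \eqref{nu2}, every block satisfies $\nu(J_I(y),\delta^{\alpha/2})\leq m+d$. Since $\|J(x)-J(y)\|\leq L\delta^\alpha$, it follows from \eqref{nu1} that
$$
\nu\big(J_I(x),\delta^{2\alpha/3}\big)\leq m+d\qquad(x\in X).
$$
Distinct blocks are separated by a cut, so the images of the corresponding operators $J_I(x)$ occupy disjoint sets of rows. Thus \eqref{nu3} applies. It shows, first, that the number $b$ of cuts satisfies
$$
b\leq\frac Am+\frac{n+1}{t^2}.
$$
Secondly, the numbers $q_I(x):=\nu(J_I(x),\delta^r)\leq m+d$ satisfy $\sum_Iq_I(x)\leq B$.

There are at most $b+1$ blocks. Split $X$ into sets $Y$ on which all the $q_I$ are constant and such that $F^j(Y)$ has diameter at most $\delta^R$ for every cut $j$. This takes at most
$$
(m+d+1)^{b+1}\delta^{-dRb}\leq\delta^{-\kappa(b+1)-dRb}
$$
sets. Apply Lemma \ref{block} to each $Y$ and each block, and take the common refinement over the blocks. This covers $Y$ by at most $\delta^{-B-\kappa(b+1)}$ sets of $d_n$-diameter at most $\delta^2$. Multiplying the two bounds and using $2\kappa\leq1$, we obtain the lemma.
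\end{proof}

\begin{proof}[Proof of Theorem \ref{cover}]
Put $\tau:=\log(1/\rho)$. Choose the integer $i_*\geq0$ for which $t_0:=2^{-i_*}\tau$ satisfies
$$
\tfrac12\log(1/\varepsilon)<t_0\leq\log(1/\varepsilon),
$$
and put $t_i:=2^it_0$. The $d_n$-diameter of $X$ is at most $e^{-t_0}$. Split $X$ into at most $(dn+d+1)^{2i_*}$ classes on which all the numbers
$$
A_i:=\nu\big(J(x),e^{-\alpha t_i/2}\big),\qquad B_i:=\nu\big(J(x),e^{-rt_i}\big)\qquad(0\leq i<i_*)
$$
are constant. If $\varepsilon$ is small, Lemma \ref{stage} can be applied within each class successively with $\delta=e^{-t_0},\dots,e^{-t_{i_*-1}}$, and we arrive at sets of diameter at most $\rho$. We sum the resulting bounds by Lemma \ref{few}, using also $\sum_{i<i_*}t_i\leq\tau$ and $\sum_i1/t_i\leq2/t_0$. This gives
\begin{align*}
\log\cov_n(X,\rho)\leq{}&k\tau+\frac{2\varTheta n}{r}+\frac{dR+1}{m}\Big(d\tau+\frac{4\varTheta n}{\alpha}\Big)+2\kappa\tau\\
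&+\frac{4(dR+1)n}{t_0}+2i_*\log(dn+d+1).
\end{align*}
We want each of the five terms after $k\tau$ to be at most $\gamma(n+\tau)/5$. For the first we choose $r$ large, which fixes $R$. For the second we then choose $m$ large, and for the third $\kappa$ small. Finally, we take $\varepsilon$ small enough for Lemma \ref{stage} and for the fourth term. The fifth term is at most $(\log_2\tau)^2+\log^2(dn+d+1)$, which is also small enough, for all $n$, once $\tau\geq\log(1/\varepsilon)$ is large. Hence $\log\cov_n(X,\rho)\leq\gamma n+(k+\gamma)\tau$.
\end{proof}

\section{Proof of Theorem \ref{tame}}

Embed $M$ smoothly in some $\Real^d$ and let $\varPi$ be a $\mathcal C^\infty$-retraction of a neighborhood onto $M$. The map $f\circ\varPi$ is tame. Theorem \ref{cover}, with $K=M$ and $k=d$, shows that $h^*(f)\leq\gamma$ for every $\gamma>0$.

\medskip
To prove \eqref{vol}, translate $M$ so that it does not meet the cube $\varSigma:=[0,1]^k\subset\Real^d$. Let $F$ be equal to $f\circ\varPi$ near $M$ and to a $\mathcal C^\infty$-extension of $\sigma$ near $\varSigma$. It is tame and maps $K:=\varSigma\cup M$ into itself. On $\varSigma$ we have $F^n=f^{n-1}\circ\sigma$. Put $\varPhi(u):=(u,F^n(u))$ for $u\in\varSigma$.

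By the chain rule, $\|D\varPhi(u)-D\varPhi(u')\|\leq C^n|u-u'|^\alpha$. So there is $\lambda>0$, independent of $n$, such that with $\rho:=e^{-\lambda n}$
\begin{equation}\label{dist}
\|D\varPhi(u)-D\varPhi(u')\|\leq\tfrac12\qquad\text{whenever }|u-u'|\leq\rho.
\end{equation}
Let $Z\subset\varSigma$ be a closed set of $d_n$-diameter at most $\rho$, let $u_0\in Z$ and $T:=D\varPhi(u_0)$. Since $|Tv|\geq|v|$, the estimate \eqref{dist} gives, for $u\in Z$,
$$
|D\varPhi(u)v|\leq\tfrac32|Tv|,\qquad|T(u-u_0)|\leq2|\varPhi(u)-\varPhi(u_0)|\leq4\rho.
$$
Hence
$$
\int_Z\|{\wedge^k}D(F^n|\varSigma)\|\leq\int_Z\|{\wedge^k}D\varPhi\|\leq\big(\tfrac32\big)^k\operatorname{vol}_k\big(T(Z)\big)\leq C\rho^k.
$$

Given $\gamma>0$, take $\varepsilon$ from Theorem \ref{cover}. For large $n$, the manifold $M$ is covered by at most $e^{(\htop(f)+\gamma)n}$ sets of $d_{n-1}$-diameter at most $\varepsilon$. Intersecting their preimages under $\sigma$ with small subcubes, we cover $\varSigma$ by at most $C(\varepsilon)e^{(\htop(f)+\gamma)n}$ sets of $d_n$-diameter at most $\varepsilon$. Each of these is covered by at most $e^{\gamma n}\rho^{-k-\gamma}$ sets $Z$ as above. Thus the left-hand side of \eqref{vol} is at most $\htop(f)+(2+\lambda)\gamma$. Since $\lambda$ does not depend on $\gamma$, \eqref{vol} follows.

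\medskip
Finally, for $k\geq1$ the space $H_k(M,\Real)$ is spanned by cycles $z$ made of smooth cubes, and its dual by smooth closed $k$-forms $\omega$. By \eqref{vol}, each of the numbers $\int_{f^n\circ z}\omega$ grows with exponential rate at most $\htop(f)$. These are the matrix entries of $f_*^n$ in degree $k$. In degree $0$ the spectral radius is $1$. This proves \eqref{EC}. \qed

\section{Two applications}

Luo and Yang \cite{LY} have recently shown that every $\mathcal C^{1,\alpha}$-map of a compact manifold has a symbolic extension. For tame maps the extension can be taken \emph{principal}; i.e. preserving the entropy of every invariant measure.

\begin{thm}
Let $f$ be a tame self-map of a compact manifold. Then $\mu\longmapsto h_\mu(f)$ is upper semicontinuous on the invariant probability measures. Every continuous potential has an equilibrium state, and in particular $f$ has a measure of maximal entropy. If $f$ is surjective, it has a principal symbolic extension.
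\end{thm}

\begin{proof}
For any continuous map of a compact metric space, $h^*(f)=0$ implies upper semicontinuity of the entropy function \cite{M2} and, in the surjective case, the existence of a principal symbolic extension \cite{BFF}. Equilibrium states exist by compactness of the space of invariant measures.
\end{proof}

The second application extends the continuity theorems of Yomdin \cite{Y2} and Newhouse \cite{N2} for $\mathcal C^\infty$-maps.

\begin{thm}
Let $M\subset\Real^d$ be a compact Nash manifold and $W$ a compact semialgebraic set. Let $\{f_w\}_{w\in W}$ be a semialgebraic family of $\mathcal C^1$ self-maps of $M$ such that $f_w(x)$ and $Df_w(x)$ are continuous in $(w,x)$. Then $w\longmapsto\htop(f_w)$ is upper semicontinuous. If $M$ is a surface and the $f_w$ are diffeomorphisms, it is continuous.
\end{thm}

\begin{proof}
Let $\varPi$ be the nearest point retraction of a closed tubular neighborhood onto $M$. The map $(w,x)\longmapsto D(f_w\circ\varPi)(x)$ is continuous and semialgebraic on a compact set, hence H\"older. By Lemma \ref{models}, the family $\{f_w\circ\varPi\}$ is uniformly tame on $M$. Given $\gamma>0$, Section 4 therefore provides one $\varepsilon$ for all $w$.

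Let $c_n(w)$ be the least number of sets covering $M$ whose $d_n$-diameter for $f_w$ is less than $\varepsilon$. It is submultiplicative in $n$ and upper semicontinuous in $w$. So the function
$$
h_\varepsilon(w):=\lim_n\tfrac1n\log c_n(w)=\inf_n\tfrac1n\log c_n(w)
$$
is upper semicontinuous. By Theorem \ref{cover}, $h_\varepsilon(w)\leq\htop(f_w)\leq h_\varepsilon(w)+\gamma$. Hence $\htop(f_w)$ is a uniform limit of upper semicontinuous functions.

For $\mathcal C^{1,\alpha}$-diffeomorphisms of a surface, the entropy is approximated by that of horseshoes, which persist under $\mathcal C^1$-perturbations \cite{KM}. This gives lower semicontinuity.
\end{proof}

\section{Final remarks}

In Theorem \ref{main} the class $\mathcal C^1$ cannot be replaced by the Lipschitz class. Consider the classical examples $z\longmapsto az^2/|z|$ on the Riemann sphere. They are semialgebraic, Lipschitz, of degree $2$, and analytic outside $0$ and $\infty$. For $a=\frac12$ the nonwandering set is $\{0,\infty\}$, so the entropy is zero and \eqref{EC} fails. For $a=1$ there are arbitrarily small invariant circles of entropy $\log2$, so the tail entropy is positive.

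\medskip
Newhouse \cite{N1} bounded the entropy of a $\mathcal C^{1,\alpha}$-map from above by the volume growth of smooth discs. Together with \eqref{vol}, this shows that the two quantities are equal for tame maps. For $\mathcal C^\infty$-maps the models are polynomials and Section 3 is not needed, so our argument proves Yomdin's inequality without $\mathcal C^p$-parametrizations. On the other hand, it gives no explicit dependence of $\varepsilon$ on $\gamma$, such as the one obtained for analytic maps in \cite{BN}.

\medskip
H\"older continuity of the derivative is essential in \eqref{contr}. It is automatic in polynomially bounded structures, but not in those which define the exponential function. There Theorem \ref{tame} covers, for example, all definable $\mathcal C^2$-maps. We do not know whether it holds for definable $\mathcal C^1$-maps whose derivative is not H\"older.

\end{document}
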